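\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\DNN}{\mathcal{DNN}}
\newcommand{\qv}{\omega_{\mathcal{Q}}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{result}{Result}

\begin{document}

\title{\bf A dichotomy for the quantum value of constraint satisfaction games}
\author{Claude}
\date{Autonomous unpublished manuscript}
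\maketitle

\begin{abstract}
We prove a dichotomy theorem for constraint satisfaction with entangled players. For every finite constraint language, deciding whether an instance has quantum value one is either possible in polynomial time or undecidable. The first case occurs exactly when the semidefinite relaxation of Feige and Lov\'asz answers this question correctly on all instances. In the second case the existence of a perfect finite-dimensional strategy is undecidable as well. The theorem makes no assumption on the language: it needs neither constants nor commutativity gadgets, and it covers both the oracular and the non-oracular games. The dividing line is not bounded width, and no algorithm can tell on which side of it a given language lies. The proof iterates a generic quantum polymorphism along an infinite tree and studies the lattice of von Neumann algebras that this produces.
\end{abstract}

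\section{Introduction}

Suppose that Alice and Bob, who cannot communicate, want to convince a referee that a system of constraints is satisfiable. Without entanglement they can do so with certainty exactly when the system has a solution. Once the allowed constraints are fixed, this problem is either in P or NP-complete, by the theorem of Bulatov \cite{Bul} and Zhuk \cite{Zhu}. In this paper we prove the corresponding dichotomy for entangled players.

Sikora and Varvitsiotis \cite{SV} expressed quantum satisfiability as a feasibility problem over the completely positive semidefinite cone. They showed that relaxing this cone to the doubly nonnegative cone gives the semidefinite program of Feige and Lov\'asz \cite{FL}, and they pointed out that the exact problem was not known to be decidable. Slofstra \cite{Slo} later proved that it is undecidable, and by $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY} the quantum value cannot even be approximated. This leaves the question of which kinds of constraints admit an algorithm. We show that whenever any algorithm recognizes quantum value one, the Feige--Lov\'asz relaxation already does.

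\paragraph{{\bf Constraint satisfaction games.}}
A {\em template} $\Gamma$ is a set of binary relations on a finite set $A$. An {\em instance} $\calI$ consists of a finite set $V$ of variables and finitely many constraints $c=(u,v,R)$, where $u,v\in V$ and $R\in\Gamma$. In the game $\calG(\calI)$ the referee picks $(u,v)\in V\times V$ uniformly, sends $u$ to Alice and $v$ to Bob, and receives $a,b\in A$. The players lose if $u=v$ and $a\ne b$, or if $(a,b)\notin R$ for some constraint $(u,v,R)$. The {\em quantum value} $\qv(\calG)$ is the supremum of the winning probability over finite-dimensional quantum strategies. Such a strategy is {\em perfect} if it wins with probability one. When $\Gamma$ is the edge relation of a graph $H$, we obtain the quantum homomorphisms to $H$ of \cite{MR}.

Relations of higher arity fit into this setting. For a language of arbitrary arity, take the template whose domain is the disjoint union of the original domain and the relations, and whose binary relations are the graphs of the coordinate maps. This gives the {\em oracular} model, in which the variables of a constraint are measured jointly. Every instance of this template reduces to an instance of the language. One rejects if a variable is used in two different sorts, merges variables tied to the same coordinate of a constraint, and fills unused coordinates with new variables.

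\paragraph{{\bf The semidefinite relaxation.}}
The Feige--Lov\'asz value $\omega(\DNN,\calG)$ is the largest winning probability of a correlation of the form $p(a,b|u,v)=\la x_{u,a},y_{v,b}\ra$. Here all inner products among the real vectors $x_{u,a},y_{v,b}$ are nonnegative, and all the sums $\sum_a x_{u,a}$ and $\sum_b y_{v,b}$ equal one unit vector. By \cite{SV} we have $\qv(\calG)\le\omega(\DNN,\calG)$.

\paragraph{{\bf Known classifications.}}
For templates of bounded width, that is, those solved classically by local consistency, entanglement does not help \cite{AKS,BZ,Cia24}. All other templates exhibit pseudo-telepathy \cite{Cia26}. The last missing case was that of linear equations modulo an odd number; see also \cite{DDZ,Fre}. The complexity of these equations is listed as open in \cite{Cia26}.

Most undecidability results rest on the commutativity gadgets of Ji \cite{Ji}. They cover Boolean languages \cite{AKS,PS,CM} and many NP-hard templates \cite{CM,CJM,CHJKM}. Ciardo, Joubert and Mottet \cite{CJM} introduced quantum polymorphisms and used them to characterize the templates that have such gadgets. Gadgets need not exist \cite{CDVZ}, and colouring with four or more colours was shown to be undecidable only recently \cite{Cul,KN}.

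\paragraph{{\bf Contributions.}}
An algorithm {\em separates} two sets of inputs if it always halts, accepts the first set and rejects the second. We call $\Gamma$ {\em hard} if no algorithm separates the instances with a perfect quantum strategy from the instances with quantum value less than one.

\begin{result}\label{res:main}
For every template $\Gamma$, exactly one of the following holds.
\begin{itemize}
\item[(i)] For every instance $\calI$, we have $\qv(\calG(\calI))=1$ if and only if $\omega(\DNN,\calG(\calI))=1$, and this condition can be tested in polynomial time.
\item[(ii)] $\Gamma$ is hard. In particular, it is undecidable whether an instance has quantum value one, and also whether it has a perfect quantum strategy.
\end{itemize}
\end{result}

The known results suggest that bounded width should be the dividing line. It is not, and unlike in the classical dichotomy, no effective criterion exists.

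\begin{result}\label{res:meta}
Some templates of unbounded width satisfy (i). No algorithm decides which of (i) and (ii) holds for a given template.
\end{result}

Alternative (i) concerns the quantum value. For the templates in (i) we do not classify the problem of deciding whether value one is attained in finite dimension.

The proof starts from a solution of a linear relaxation. We move it to a fixed point of a generic quantum polymorphism and iterate that polymorphism along an infinite tree. Each variable then carries a finite lattice of von Neumann algebras. Unless $\Gamma$ is hard, this lattice is distributive and its conditional expectations commute. These properties let us build a quantum strategy one algebra at a time.

Several ingredients come from elsewhere. The consistency notion is a measure version of the weak Prague instances of Barto and Kozik \cite{BK16}; see also \cite{Bra}. Correlation decay under iterated classical polymorphisms appears in \cite{KS,BR}. Our tree algebras are a noncommutative form of the recursive tree processes of Aldous and Bandyopadhyay \cite{AB}. Equality in a spectral bound is used to constrain quantum polymorphisms in \cite{CHJKM}. Our reductions use the long code as in \cite{BBKO,CJM}, and the use of short lists is modelled on \cite{BK22}.

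\paragraph{{\bf Paper organization.}}
Section~\ref{sec:prelim} fixes notation and states the two undecidability theorems from which we reduce. Section~\ref{sec:flat} introduces the linear relaxation and its fixed points. Section~\ref{sec:hard} gives two sufficient conditions for hardness, and Section~\ref{sec:tree} applies them to tree algebras. Section~\ref{sec:dich} proves Results~\ref{res:main} and~\ref{res:meta}. Appendix~\ref{app} treats linear systems modulo a prime.

\section{Notation and background}\label{sec:prelim}

\paragraph{{\bf Tracial algebras.}}
A {\em tracial algebra} is a von Neumann algebra $M$ with separable predual and a faithful normal tracial state $\tau$. Embeddings are unital and preserve the trace. We write $\la x,y\ra=\tau(x^*y)$ and $\|x\|$ for the inner product and norm of $L^2(M)$, and $\|x\|_\infty$ for the operator norm. The conditional expectation $E_N$ onto a subalgebra $N$ is the orthogonal projection onto $L^2(N)$. It is positive and $N$-bimodular.

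The {\em rank} $\rk(x)$ is the trace of the range projection of $x$, so that $|\tau(x)|\le\rk(x)^{1/2}\|x\|$. For matrices over $M$ we use the unnormalized matrix trace. Thus a product of an $m\times d$ matrix and a $d\times m$ matrix has rank at most $d$. A {\em PVM} is a finite family of projections with sum $1$. We regard commuting PVMs as jointly distributed random variables.

A tracial algebra is {\em embeddable} if it embeds in a tracial ultraproduct of matrix algebras. Finite-dimensional and commutative algebras are embeddable. The class is closed under tensor products, weighted countable direct sums, and separable subalgebras of ultraproducts.

\paragraph{{\bf Operator solutions.}}
An {\em operator solution} of $\calI$ consists of PVMs $(P_{v,a})_{a\in A}$, one for each $v\in V$, such that $P_{u,a}P_{v,b}=0$ whenever $(u,v,R)$ is a constraint and $(a,b)\notin R$. The game $\calG(\calI)$ has a perfect quantum strategy if and only if there is a finite-dimensional operator solution \cite{PSSTW}. It has quantum value one if and only if there is an operator solution in an embeddable algebra \cite{KPS}.

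\paragraph{{\bf Quantum polymorphisms.}}
Let $I$ be a finite nonempty set. A {\em polymorphism} $f$ with coordinates $I$ consists of an embeddable algebra and PVMs $(P_{x,a})_{a\in A}$ in it, one for each $x\in A^I$, such that
\[
P_{x,a}P_{y,b}=0\quad\text{whenever } R\in\Gamma,\ (x_i,y_i)\in R\text{ for all } i,\text{ and } (a,b)\notin R.
\]
For $\phi:A\to\C$ we set $\phi_f(x)=\sum_a\phi(a)P_{x,a}$. For $\pi:I\to J$, the {\em minor} $f^\pi$ has the same algebra and assigns to $y\in A^J$ the PVM of $y\circ\pi$. Polymorphisms can be composed: $f(g_1,\dots,g_n)$ has the projections
\[
\sum_{b\in A^n}P^f_{b,a}\otimes P^{g_1}_{x^1,b_1}\otimes\dots\otimes P^{g_n}_{x^n,b_n}.
\]
A polymorphism acts on signed measures $\mu$ on $A$ and $\nu$ on $A\times A$ by
\[
f(\mu)(a)=\sum_x\mu^{\otimes I}(x)\,\tau(P_{x,a}),\qquad
f(\nu)(a,b)=\sum_{x,y}\nu^{\otimes I}(x,y)\,\tau(P_{x,a}P_{y,b}).
\]
This action respects composition. It takes a coupling of probability measures $\mu,\mu'$ to a coupling of $f(\mu),f(\mu')$, and it preserves the property of being supported on $R\in\Gamma$. For a probability measure $\nu$, expanding the square gives
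\begin{equation}\label{eq:dist}
\Ex_{(x,y)\sim\nu^{\otimes I}}\|\phi_f(x)-\psi_f(y)\|^2=\Ex_{(a,b)\sim f(\nu)}|\phi(a)-\psi(b)|^2.
\end{equation}

\paragraph{{\bf Projection games and linear systems.}}
A {\em projection system} consists of finitely many sites $s$, a finite nonempty label set $I_s$ for each site, and some maps $\pi:I_s\to I_t$. An operator solution consists of PVMs $(Q_{s,i})_{i\in I_s}$ on a nonzero Hilbert space such that $Q_{t,j}=\sum_{\pi(i)=j}Q_{s,i}$ for each of these maps. In a {\em projection game} the maps lead from Alice's sites to Bob's. The referee draws one of them from a given distribution and checks that it sends Alice's label to Bob's.

\begin{theorem}[\cite{JNVWY,DSV}]\label{thm:mip}
For every $\varepsilon>0$, no algorithm separates the projection games with a finite-dimensional operator solution from those with quantum value at most $\varepsilon$.
\end{theorem}

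This is $\mathrm{MIP}^*=\mathrm{RE}$ for oracularized games \cite{JNVWY}, followed by parallel repetition \cite{DSV}; see also \cite{CM,MS}.

A linear system over $\Fp$ is a projection system. Its sites are the variables, with label set $\Fp$, and the equations, labelled by their local solutions. All label sets are affine spaces and all maps are affine. An operator solution amounts to unitaries $x$ with $x^p=1$ that commute within each equation and satisfy the equations multiplicatively. The following is proved in Appendix~\ref{app}. For $p=2$ it is close to the results of \cite{Slo}.

\begin{theorem}\label{thm:lin}
For every prime $p$, no algorithm separates the linear systems over $\Fp$ with a finite-dimensional operator solution from those with no operator solution.
\end{theorem}

\section{Flat solutions and stationary measures}\label{sec:flat}

In this section we replace the semidefinite relaxation by a weaker one that can be tested exactly in polynomial time. We then move its solutions to fixed points of a single polymorphism.

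\paragraph{{\bf Flat solutions.}}
A {\em fractional solution} of $\calI$ consists of a probability measure $\mu_v$ on $A$ for each variable and, for each constraint $c=(u,v,R)$, a coupling $\nu_c$ of $\mu_u$ and $\mu_v$ supported on $R$. It defines a graph on the pairs $(v,S)$ with $S\subseteq A$. We join $(u,S)$ and $(v,S')$ if $1_S(a)=1_{S'}(b)$ holds $\nu_c$-almost surely for some constraint $c=(u,v,R)$.

\begin{definition}
A fractional solution is {\em flat} if $\mu_v(S\triangle S')=0$ whenever $(v,S)$ and $(v,S')$ lie in the same component of this graph.
\end{definition}

\begin{proposition}\label{prop:flat}
If $\omega(\DNN,\calG(\calI))=1$, then $\calI$ has a flat solution. For a fixed template, the existence of a flat solution can be decided in polynomial time.
\end{proposition}

\begin{proof}
Take vectors of value one, with common sum $k$. Then $\la x_{v,a},y_{v,a}\ra=\la x_{v,a},k\ra\ge\|x_{v,a}\|^2$, and likewise $\la x_{v,a},y_{v,a}\ra\ge\|y_{v,a}\|^2$. Hence $x_{v,a}=y_{v,a}$, and $\nu_c(a,b)=\la x_{u,a},x_{v,b}\ra$ defines a fractional solution. The squared distance between $\sum_{a\in S}x_{u,a}$ and $\sum_{b\in S'}x_{v,b}$ is the $\nu_c$-probability that $1_S(a)\ne1_{S'}(b)$. So these sums are constant on components, which gives flatness.

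For the algorithm, keep a set of pairs $(v,a)$ at which every flat solution is known to vanish. By linear programming, find a fractional solution of maximal support that vanishes at these pairs. Reject if there is none, and accept if it is flat. Otherwise some $(v,S)$ and $(v,S')$ are connected although $\mu_v(S\triangle S')>0$. They remain connected for every solution with smaller support. So we may add the pairs $(v,a)$ with $a\in S\triangle S'$ and repeat. This happens at most $|V||A|$ times.
\end{proof}

\paragraph{{\bf A generic polymorphism.}}
The next lemma takes the place of passing to a core. It is a standard fact about compact affine semigroups \cite{CC}.

\begin{lemma}\label{lem:e}
There is a unary polymorphism $e$ such that $e(g(e(\nu)))=e(\nu)$ for every unary polymorphism $g$ and every signed measure $\nu$ on $A\times A$.
\end{lemma}

\begin{proof}
The linear maps $\nu\mapsto g(\nu)$ form a compact convex semigroup that contains the identity. Let $e$ induce an idempotent $U$ of least rank. For $U'$ in the semigroup put $W=UU'U$. The Ces\`aro limit $U_0$ of the powers of $W$ is an idempotent in the semigroup, with $U_0=UU_0U$ and $WU_0=U_0$. Minimality gives $U_0=U$, so $W=WU=U$.
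\end{proof}

We fix $e$ and call the polymorphisms $e(f)$ {\em normalized}. Their minors are normalized too. Put $n=|A|^2+2$. Choose a sequence of $n$-ary polymorphisms that is dense for convergence of the traces of all monomials, and let $f_0$ be its direct sum with positive weights. Set $F=e(f_0)$, and from now on let $M$ denote the algebra of $F$. A measure is {\em stationary} if $F$ fixes it. We use two properties.
\begin{itemize}
\item[(G1)] Every polynomial identity among the projections of $F$ holds for every normalized polymorphism of arity $n$.
\item[(G2)] A stationary measure on $A\times A$ is fixed by every normalized unary polymorphism.
\end{itemize}
The first follows from density. The second follows from Lemma~\ref{lem:e}, since a stationary measure lies in the range of $e$.

Property (G1) also reaches other arities. If some tuples in $A^I$, written as rows, have at most $n$ distinct columns, then their PVMs belong to a single $n$-ary minor. Every identity that we transfer by (G1) is of this kind.

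\begin{proposition}\label{prop:stat}
If $\calI$ has a flat solution, then it has one in which all $\mu_v$ and $\nu_c$ are stationary.
\end{proposition}

\begin{proof}
Let $(\mu^0_v,\nu^0_c)$ be flat. Let $\mathcal K$ be the closure of the set of its images under all polymorphisms. Direct sums show that $\mathcal K$ is convex, and composition shows that $F$ maps $\mathcal K$ into itself. By Brouwer's theorem it suffices to prove that every point of $\mathcal K$ is flat.

Fix a closed walk $v=v_0,\dots,v_m=v$ along constraints $c_1,\dots,c_m$, each used in either direction. The couplings $\nu^0_{c_j}$ define a Markov chain along the walk. Let $T$ be its transition operator on $L^2(\mu^0_v)$, which is a product of conditional expectations. If $\|T\psi\|=\|\psi\|$, then each of these leaves the function unchanged almost surely. Applying flatness to level sets gives $T\psi=\psi$. So $T$ is the direct sum of an identity and an operator of norm $\lambda<1$.

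Every tensor power of $T$ is again the direct sum of an identity and an operator of norm at most $\lambda$. Run the chain independently in each coordinate of $I$, obtaining $x^0,\dots,x^m\in A^I$. For functions $\Phi,\Psi$ with values in a Hilbert space we get
\[
\Ex\|\Phi(x^0)-\Psi(x^m)\|^2\ge\tfrac{1-\lambda}{2}\,\Ex\|\Phi(x^0)-\Psi(x^0)\|^2.
\]
Take sets $S_0,\dots,S_m$ and a polymorphism $f$, and let $\Phi=(1_{S_0})_f$ and $\Psi=(1_{S_m})_f$. The triangle inequality and \eqref{eq:dist} show that the image $(\mu_v,\nu_c)$ of our solution under $f$ satisfies
\[
\Big(\tfrac{1-\lambda}{2}\,\mu_v(S_0\triangle S_m)\Big)^{1/2}\le\sum_{j=1}^m\nu_{c_j}\big[1_{S_{j-1}}\ne1_{S_j}\big]^{1/2}.
\]
Since $\lambda$ does not depend on $f$, this holds throughout $\mathcal K$, and flatness follows.
\end{proof}

\section{Two sufficient conditions for hardness}\label{sec:hard}

In this section we show that $\Gamma$ is hard whenever its normalized polymorphisms can be decoded in one of two ways.

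Both reductions use the {\em long code instance} of a projection system. It has a variable $(s,x)$ for each site $s$ and each $x\in A^{I_s}$. For each $R\in\Gamma$ we impose $R$ on $(s,x),(s,y)$ whenever $(x_i,y_i)\in R$ for all $i$. For each map $\pi:I_s\to I_t$ we identify $(t,y)$ with $(s,y\circ\pi)$.

A finite-dimensional operator solution $Q$ of the system gives one of the instance, namely $P_{(s,x),a}=\sum_{i:\,x_i=a}Q_{s,i}$. Conversely, suppose that the instance has quantum value one. Composing an operator solution with $e$ gives normalized polymorphisms $f_s$, all in one algebra, such that $f_t=f_s^\pi$ for every map $\pi:I_s\to I_t$.

\paragraph{{\bf List decoders.}}
For a prime $p$ let $\Aff(I)=\{\chi\in\Fp^I:\sum_i\chi_i=1\}$. We view $I$ as the set of unit vectors in $\Aff(I)$, and we extend maps $\pi:I\to J$ linearly.

\begin{definition}
A {\em list decoder} with prime $p$ and bound $d$ assigns two objects to each normalized polymorphism $f$ with coordinates $I$: a commutative subalgebra $Z_f$ of its algebra, and a random set $S_f\subseteq\Aff(I)$ of size at most $d$, given by a PVM in $Z_f$. We require:
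\begin{itemize}
\item[(a)] if $g=f^\pi$, then $Z_g\subseteq Z_f$ and $S_g\subseteq\pi(S_f)$ almost surely;
\item[(b)] if $f$ is unary, then $S_f\ne\emptyset$ with positive probability.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:list}
If $\Gamma$ has a list decoder, then $\Gamma$ is hard.
\end{proposition}

\begin{proof}
Given a linear system over $\Fp$, form a new projection system. Its sites are the tuples $\mathbf s$ of at most $d$ old sites, including the empty tuple, with product label sets. Its maps either drop the last entry or apply an old map to the last entry. The $d$-th tensor power of a finite-dimensional operator solution of the linear system solves the new system, and hence its long code instance.

Suppose that this instance has quantum value one, and write $S_{\mathbf s}$ for the list of $f_{\mathbf s}$. Let $\ell(\mathbf s)$ be the largest size that $S_{\mathbf s}$ takes with positive probability. Then $\ell(\emptyset)=1$, $\ell\le d$, and $\ell$ does not decrease when a tuple is extended. So some $\mathbf s$ of length less than $d$ satisfies $\ell(\mathbf s,s)=\ell(\mathbf s)$ for all $s$. Choose a set $S$ of size $\ell(\mathbf s)$ for which the projection $q$ of the event $S_{\mathbf s}=S$ is nonzero, and fix $\chi^0\in S$.

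By (a), $q$ lies in each of the algebras $Z_{f_{(\mathbf s,s)}}$. On this event, dropping the last entry maps $S_{(\mathbf s,s)}$ bijectively onto $S$. Let $\chi$ be the preimage of $\chi^0$, and give $s$ the label $\sum_{\mathbf i,i}\chi_{(\mathbf i,i)}\,i$. This affine combination lies in $I_s$, so we have defined a PVM for $s$ on the range of $q$.

Let $\pi:I_s\to I_t$ be an old map. By (a) and the equality of sizes, it sends $S_{(\mathbf s,s)}$ bijectively onto $S_{(\mathbf s,t)}$ on the event $q$. Being affine, it sends the label of $s$ to the label of $t$. So the linear system has an operator solution, and Theorem~\ref{thm:lin} applies.
\end{proof}

\paragraph{{\bf Rank decoders.}}
The second condition does not require any commutation.

\begin{definition}
A {\em rank decoder} with constants $B,d,\gamma>0$ assigns to each normalized polymorphism $f$ with coordinates $I$ elements $\Xi_{f,i}$, $i\in I$, of its algebra, such that
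\[
\Xi_{f^\pi,j}=\sum_{\pi(i)=j}\Xi_{f,i},\qquad\|\Xi_{f,i}\|_\infty\le B,\qquad\sum_i\rk(\Xi_{f,i})\le d,\qquad\Big|\sum_i\tau(\Xi_{f,i})\Big|\ge\gamma.
\]
\end{definition}

\begin{proposition}\label{prop:rank}
If $\Gamma$ has a rank decoder, then $\Gamma$ is hard.
\end{proposition}

\begin{proof}
Binary minors show that $\|\sum_i\pm\Xi_{f,i}\|_\infty\le2B$ for all signs. Averaging over the signs gives $\sum_i\Xi_{f,i}\Xi_{f,i}^*\le4B^2$. So the operators $\Xi_{f,i}\Xi_{f,i}^*/4B^2$ can be enlarged to positive operators with sum $1$, which form a measurement.

If $g=f^\pi$, two applications of the Cauchy--Schwarz inequality give
\[
\frac{\gamma^2}{d}\le\sum_j\|\Xi_{g,j}\|^2=\sum_i\tau(\Xi_{g,\pi(i)}^*\Xi_{f,i})\le\sqrt d\,\Big(\sum_i\tau\big(\Xi_{f,i}\Xi_{f,i}^*\,\Xi_{g,\pi(i)}\Xi_{g,\pi(i)}^*\big)\Big)^{1/2}.
\]
Suppose that the long code instance of a projection game has quantum value one. Pairing the measurements of the $f_s$ by the trace gives a correlation that wins the projection game with probability at least $\gamma^4/(16B^4d^3)$. It is a limit of quantum correlations, because the algebra is embeddable. Apply Theorem~\ref{thm:mip} with a smaller $\varepsilon$.
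\end{proof}

\section{Tree algebras of a template that is not hard}\label{sec:tree}

In this section we attach von Neumann algebras to stationary measures and establish three properties of them. The failure of any one of these properties produces a decoder.

\paragraph{{\bf Tree algebras.}}
Let $\mu$ be a stationary probability measure with support $D$, and let $C(D)$ be the algebra of functions on $D$ with trace $\mu$. By stationarity, $F$ maps $D^n$ into $D$ with certainty, and $\theta(\phi)=\phi_F|_{D^n}$ defines an embedding
\[
\theta:C(D)\to M\otimes C(D)^{\otimes n}.
\]
A unital $*$-subalgebra $L\subseteq C(D)$ corresponds to a partition of $D$, whose blocks we call the {\em atoms} of $L$. We call $L$ {\em invariant} if $\theta(L)\subseteq M\otimes L^{\otimes n}$. Invariant algebras form a finite lattice under intersection and generation. By (G1), every normalized $f$ maps $D^I$ into $D$. Moreover, if $L$ is invariant, $\phi\in L$ and $x\in D^I$, then $\phi_f(x)$ depends only on the atoms that contain the $x_i$.

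For invariant $L$ put $N^{(0)}(L)=L$ and $N^{(k+1)}(L)=M\otimes N^{(k)}(L)^{\otimes n}$. Thus $N^{(k)}(L)=M_k\otimes L^{\otimes n^k}$, where $M_k$ is a tensor power of $M$. The maps $\id\otimes\theta^{\otimes n^k}$ embed each of these algebras in the next. The {\em tree algebra} $N(L)$ is the tracial algebra generated by their union. It satisfies
\begin{equation}\label{eq:self}
N(L)=M\otimes N(L)^{\otimes n},
\end{equation}
where $\phi\in L$ on the left corresponds to $\theta(\phi)$ on the right.

\begin{lemma}\label{lem:gap}
Let $\nu$ be a stationary coupling of measures with supports $D,D'$, and let $L\subseteq C(D)$ and $L'\subseteq C(D')$ be invariant. Regard both as subalgebras of $L^\infty(\nu)$. Then $L_0=L\cap L'$ is invariant, and $N_0=N(L_0)$ is a common subalgebra of $N(L)$ and $N(L')$.

The $L^2(\nu)$-pairing of $L$ and $L'$ extends to a pairing $\la\xi,T\eta\ra$ of $N(L)$ and $N(L')$. The operator $T$ is $N_0$-bimodular, and it is the direct sum of the identity on $L^2(N_0)$ and an operator of norm less than one between the orthogonal complements.
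\end{lemma}

\begin{proof}
If $\phi\in L$ and $\psi\in L'$ agree almost surely, then so do $\theta(\phi)$ and $\theta(\psi)$, by \eqref{eq:dist}. Their common value lies in $(M\otimes L^{\otimes n})\cap(M\otimes L'^{\otimes n})=M\otimes L_0^{\otimes n}$. This proves the first part.

The orthogonal projection $T_0:L'\to L$ in $L^2(\nu)$ is an $L_0$-module map. It is the identity on $L_0$ and has norm $\lambda<1$ on the complement. By stationarity, the pairings defined by $\id\otimes T_0^{\otimes n^k}$ at the different levels are compatible. They therefore define a bimodular contraction $T$. Let $E_k$ be the expectation onto $N^{(k)}(L_0)$. For $\xi,\eta$ at level at most $k$,
\[
|\la\xi,T\eta\ra-\la E_k\xi,E_k\eta\ra|\le\lambda\,\|\xi-E_k\xi\|\,\|\eta-E_k\eta\|.
\]
Letting $k\to\infty$ gives the same inequality with $E_{N_0}$ in place of $E_k$, which is the claim.
\end{proof}

\begin{lemma}\label{lem:lattice}
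For invariant $L,L'\subseteq C(D)$ we have $N(L\cap L')=N(L)\cap N(L')$, and the products from $N(L)N(L')$ span a dense subspace of $N(L\vee L')$. Moreover, $\bar L=C(D)\cap N(L)$ is invariant and $N(\bar L)=N(L)$.
\end{lemma}

\begin{proof}
For the first claim apply Lemma~\ref{lem:gap} to the diagonal coupling, for which $\la\xi,T\eta\ra=\la\xi,\eta\ra$. The second claim holds at every finite level. Finally, \eqref{eq:self} shows that $\theta(\bar L)$ lies in $(M\otimes C(D)^{\otimes n})\cap(M\otimes N(L)^{\otimes n})=M\otimes\bar L^{\otimes n}$, and that $N^{(k)}(\bar L)\subseteq N(L)$ for all $k$.
\end{proof}

\paragraph{{\bf Additive functions.}}
Let $L_0$ be a common invariant subalgebra of $C(D)$ and $C(D')$ as in Lemma~\ref{lem:gap}; the two sides may coincide. Write $E_0$ for the expectation onto $N_0=N(L_0)$, and put $\phi^\circ=\phi-E_0\phi$. In the decomposition \eqref{eq:self} we have $E_0=\id\otimes E_0^{\otimes n}$. It follows that
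\begin{equation}\label{eq:kappa}
\kappa(a,b)=\tau\big(E_0(1_a)\,E_0(1_b)\big),\qquad a\in D,\ b\in D',
\end{equation}
is a stationary coupling.

For $S\subseteq[n]$, let $\phi_S$ be obtained from $\theta(\phi)$ by applying $1-E_0$ in the positions in $S$ and $E_0$ in the others. These vectors are mutually orthogonal, and $\phi^\circ=\sum_{S\ne\emptyset}\phi_S$.

From here on $\phi$ and $\psi$ are real-valued. For invariant algebras $L\subseteq C(D)$ and $L'\subseteq C(D')$, consider the finite-dimensional real Hilbert spaces $H=\{\phi^\circ:\phi\in L\}$ and $H'=\{\psi^\circ:\psi\in L'\}$. For a linear map $W:H'\to H$, let $W_S$ denote $W$ applied in every position in $S$.

A function $\Phi$ is {\em additive} on $X^I$ if it is a sum of functions of single coordinates there. In that case $\Delta_i^{a,a'}\Phi$ denotes its change when coordinate $i$ goes from $a\in X$ to $a'\in X$.

\begin{lemma}\label{lem:equality}
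Let $W:H'\to H$ have norm $\rho\in(0,1)$. Suppose that $\phi_k\in L$ and $\psi_k\in L'$ satisfy $\sum_k\|\phi_k^\circ\|^2=\sum_k\|\psi_k^\circ\|^2=1$ and
\[
\sum_k\sum_{S\ne\emptyset}\la(\phi_k)_S,W_S(\psi_k)_S\ra=\rho.
\]
Then $(\phi_k)_S=0$ and $(\psi_k)_S=0$ for $|S|\ge2$, and $\rho\,(\phi_k)_{\{i\}}=W_{\{i\}}(\psi_k)_{\{i\}}$ for all $i$. For every normalized $f$ and every atom $X$ of $C(D)\cap N_0$, the function $(\phi_k)_f$ is additive on $X^I$. The same holds for $\psi_k$ and $D'$.
\end{lemma}

\begin{proof}
Each term is at most $\rho^{|S|}(\|(\phi_k)_S\|^2+\|(\psi_k)_S\|^2)/2$, and these bounds sum to at most $\rho$. Equality throughout gives the first assertions. In particular, applying $1-E_0$ in any two positions annihilates $\theta(\phi_k)$. For $a,a'\in X$, the functional $\phi\mapsto\phi(a')-\phi(a)$ vanishes on $C(D)\cap N_0$, so it factors through $1-E_0$. Hence all mixed second differences of $\theta(\phi_k)$ on $X^n$ vanish. By (G1) the same is true for $f$.
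\end{proof}

\begin{lemma}\label{lem:path}
Let $R\subseteq X\times Y$ be a connected bipartite graph with parts $X,Y$. Let $i\ne j$, $a,a'\in X$ and $b,b'\in Y$. There is a signed measure on $R^n$ with the following properties. Every function of $x$ alone or of $y$ alone has integral zero. If $\Phi:X^n\to M$ and $\Psi:Y^n\to M$ are additive, then $\Phi(x)\Psi(y)$ has integral $(\Delta_i^{a,a'}\Phi)(\Delta_j^{b,b'}\Psi)$, and $\Psi(y)\Phi(x)$ has integral $(\Delta_j^{b,b'}\Psi)(\Delta_i^{a,a'}\Phi)$.
\end{lemma}

\begin{proof}
The alternating sum of the edges of a path from $a'$ to $a$ is a signed measure on $R$ with marginals $\delta_{a'}-\delta_a$ and $0$. Similarly there is one with marginals $0$ and $\delta_{b'}-\delta_b$. Use these in positions $i$ and $j$, and point masses elsewhere.
\end{proof}

\paragraph{{\bf Commuting expectations.}}
The first property is a form of conditional independence.

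\begin{proposition}\label{prop:square}
Suppose that $\Gamma$ is not hard. For all invariant $L,L'\subseteq C(D)$ we have $E_{N(L)}E_{N(L')}=E_{N(L\cap L')}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lattice} we may replace $L,L'$ by $\bar L,\bar L'$. Then $L_0=L\cap L'$ equals $C(D)\cap N_0$. Let $W:H'\to H$ be the orthogonal projection. Its norm $\rho$ is less than one, by Lemma~\ref{lem:gap}. If $\rho=0$, then $\la\xi,\eta\ra=\la E_0\xi,E_0\eta\ra$ holds on $L\times L'$. By \eqref{eq:self} it then holds at every level, and we are done. We assume $\rho>0$ and construct a list decoder.

Choose $\phi\in L$ and $\psi\in L'$ with $\|\phi^\circ\|=\|\psi^\circ\|=1$ and $\la\phi^\circ,\psi^\circ\ra=\rho$. Expanding this inner product over the sets $S$ shows that Lemma~\ref{lem:equality} applies. Fix an atom $X$ of $L_0$. The atoms of $L$ and of $L'$ inside $X$, joined when they meet, form a connected bipartite graph. As $\phi_F(x)$ commutes with $\psi_F(x)$, Lemma~\ref{lem:path} gives
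\begin{equation}\label{eq:comm}
\big[\Delta_i^{a,a'}\phi_F,\ \Delta_j^{b,b'}\psi_F\big]=0\qquad(i\ne j,\ \ a,a',b,b'\in X).
\end{equation}

Next we compare the differences of $\phi_F$ and $\psi_F$ in one position $j$. By Lemma~\ref{lem:equality}, applying $\rho(1-E_0)$ to $\theta(\phi)$ in position $j$ gives the same result as applying $W(1-E_0)$ to $\theta(\psi)$ there. Evaluate the other positions at $a$, and apply the functional $\alpha(\xi^\circ)=\xi(a')-\xi(a)$ in position $j$. On one side we obtain $\rho\,\Delta_j^{a,a'}\phi_F$. On the other we obtain the functional $\beta(\eta)=\alpha(W\eta^\circ)$ applied to $\psi_F(a,\dots,\cdot,\dots,a)$. Now $\beta(1)=0$. Also $\beta(1_X\eta)=\beta(\eta)$, because $E_0$ and $W$ commute with multiplication by $1_X\in N_0$. Hence $\Delta_j^{a,a'}\phi_F$ is a linear combination of the $\Delta_j^{b,b'}\psi_F$ with $b,b'\in X$. By \eqref{eq:comm} and (G1), for every normalized $f$ the self-adjoint operators $\Delta_i^{a,a'}\phi_f$, $i\in I$, commute.

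The measure $\kappa$ on $D\times D$ is supported on pairs that lie in a common atom of $L_0$. For a normalized unary $g$, (G2) and \eqref{eq:dist} give
\[
\Ex_{(a,a')\sim\kappa}\|\phi_g(a)-\phi_g(a')\|^2=\Ex_{(a,a')\sim\kappa}|\phi(a)-\phi(a')|^2=2\|\phi^\circ\|^2=2.
\]
Given $f$, let $g$ be its unary minor. Let $(a,a')$ be the first pair in the support of $\kappa$, in a fixed order, with $\phi_g(a)\ne\phi_g(a')$. This pair is the same for all minors of $f$. Let $Z_f$ be generated by the operators $\Delta_i=\Delta_i^{a,a'}\phi_f$, and let $S_f$ be the random set $\{i:\Delta_i\ne0\}$. Condition (b) holds by the choice of the pair. Condition (a) holds because the differences of a minor are sums of the $\Delta_i$ over the fibres of $\pi$.

Finally, all the $\phi_f(x)$ are annihilated by one monic polynomial of degree $m=|A|$. Taking the mixed difference of this identity in $m$ distinct coordinates gives $m!\,\Delta_{i_1}\cdots\Delta_{i_m}=0$. So $|S_f|<m$. We have a list decoder, for any prime, which contradicts Proposition~\ref{prop:list}.
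\end{proof}

\paragraph{{\bf Distributivity.}}
The second property fails for linear equations.

\begin{proposition}\label{prop:distr}
Suppose that $\Gamma$ is not hard. The algebras $N(L)$, for invariant $L\subseteq C(D)$, form a distributive lattice.
\end{proposition}

\begin{proof}
If $N_1\subseteq N_3$ and $N_2$ belong to the lattice, Proposition~\ref{prop:square} gives $E_{N_3}(\xi\eta)=\xi\,E_{N_2\cap N_3}(\eta)$ for $\xi\in N_1$ and $\eta\in N_2$. By Lemma~\ref{lem:lattice}, $N_3\cap(N_1\vee N_2)=N_1\vee(N_2\cap N_3)$. So the lattice is modular. If it is not distributive, it therefore contains $N_1,N_2,N_3$ with all pairwise intersections equal to some $N_0$ and all pairwise joins equal to some $N_4\ne N_0$. We construct a list decoder from this configuration.

Let $L_i$ be the least invariant algebra with $N(L_i)\supseteq N_i$. By Lemma~\ref{lem:lattice} it exists, $N(L_i)=N_i$, and $L_i\vee L_j=L_4$ for distinct $i,j\in\{1,2,3\}$. So an atom $t$ of $L_4$ has three {\em components}, namely the atoms of $L_1,L_2,L_3$ that contain it, and any two of them determine $t$.

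\smallskip\noindent{\em A Latin square.}
For distinct $i,j\in\{1,2,3\}$, $\xi\in L_i$ and $\eta\in L_j$, Proposition~\ref{prop:square} gives
\begin{equation}\label{eq:indep}
E_0(\xi\eta)=E_0\big(\xi\,E_{N_i}(\eta)\big)=E_0(\xi)\,E_0(\eta).
\end{equation}
Thus $E_0(L_i)$ commutes with $E_0(L_j)$. Since $E_0(L_3)$ lies in the algebra generated by $E_0(L_1)$ and $E_0(L_2)$, its elements also commute with each other. By symmetry, all the operators $m_t=E_0(1_t)$ commute. They are positive and sum to $1$. They are not all projections, since otherwise $\|1_t-m_t\|=0$ for all $t$ and $L_4\subseteq N_0$. Hence $m_tm_{t'}\ne0$ for some $t\ne t'$.

Choose a character of the C$^*$-algebra generated by the $m_t$ that does not vanish on this product. Its values on the $m_t$ form a probability distribution on the atoms of $L_4$. By \eqref{eq:indep}, the three components are pairwise independent under this distribution. Its support is therefore a Latin square of order at least two. Any two members $t,t'$ of the support satisfy $\kappa(t\times t')=\tau(m_tm_{t'})>0$.

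Pass to a minimal subsquare of order at least two. After relabelling the components, it has the form $\{(x,y,xy):x,y\in G\}$, where $G$ is a loop, that is, a quasigroup with identity. By minimality, $G$ has no subloops other than $\{1\}$ and $G$.

\smallskip\noindent{\em Polymorphisms of the square.}
Let $f$ be normalized. For $x,y\in G^I$, applying $f$ to the atoms $(x_i,y_i,x_iy_i)$ gives a PVM whose outcomes are atoms of $L_4$. By invariance, its three components are PVMs $Q_1(x),Q_2(y),Q_3(xy)$ that depend only on the arguments shown. Any two of them generate the third. It follows that $Q_i(x)$ commutes with $Q_j(y)$ for all $x,y$ when $i\ne j$, and then also when $i=j$. Let $Z_f$ be the commutative algebra that they generate.

A character of $Z_f$ gives maps $h_1,h_2,h_3$ on $G^I$ such that any two of $h_1(x),h_2(y),h_3(xy)$ determine the third. Setting $y=1$ or $x=1$ shows that the three maps induce the same partition of $G^I$. This partition is compatible with multiplication. We thus obtain a random homomorphism $h$ from $G^I$ onto a loop with at most $|A|$ elements. For a minor, $h$ is replaced by $y\mapsto h(y\circ\pi)$.

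We claim that $h$ is injective when $f$ is unary. The Markov chain that $f$ defines on $D\times D$ has stationary measure $\kappa$, by (G2). It never leaves the set of pairs that lie in a common atom of $L_4$. By stationarity, it cannot enter this set from a pair outside it of positive $\kappa$-measure. Since $\kappa(t\times t')>0$ for all members $t,t'$ of the square, the claim follows.

\smallskip\noindent{\em The lists.}
Suppose first that $G$ is the additive group of $\Fp$ for a prime $p$. Let $S_f$ consist of those $\chi\in\Aff(I)$ that vanish on $\ker h$ as linear functionals. There are at most $|A|$ of them. Condition (a) holds because linear functionals extend from a subspace of $G^I/\ker h$ to the whole space. Condition (b) follows from the claim.

Otherwise, let $h^i:G\to h(G^I)$ be the restriction of $h$ to the $i$-th factor, and let $S_f$ be the set of $i$ for which $h^i$ is nontrivial. The restrictions for a minor are products of the $h^i$ over the fibres of $\pi$. This gives (a), and the claim gives (b). A nontrivial $h^i$ is injective, since its kernel is a subloop. If $h^i=h^j$ for some $i\ne j$, then the common image satisfies $\xi\eta=\eta\xi$ and $(\xi\eta)(\xi'\eta')=(\xi\xi')(\eta\eta')$, so it is an abelian group. For $i\in S_f$ this would make $G$ cyclic of prime order. Hence the maps $h^i$ with $i\in S_f$ are distinct, and $|S_f|\le|A|^{|A|}$.

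In both cases we have a list decoder, which contradicts Proposition~\ref{prop:list}.
\end{proof}

\paragraph{{\bf Constraints are enforced by the common algebra.}}
The third property concerns two variables joined by a constraint.

\begin{proposition}\label{prop:support}
Suppose that $\Gamma$ is not hard. Let $\nu$ be a stationary coupling of measures with supports $D,D'$, and let $R$ be its support. Let $L_0=C(D)\cap C(D')$ inside $L^\infty(\nu)$. Then $E_0(1_a)\,E_0(1_b)=0$ for all $(a,b)\in(D\times D')\setminus R$.
\end{proposition}

\begin{proof}
The two factors are positive, so we must show that $\kappa$ is supported on $R$. Take $L=C(D)$ and $L'=C(D')$. For $W:H'\to H$ define a signed measure by
\[
\nu_W(\phi\otimes\psi)=\kappa(\phi\otimes\psi)+\la\phi^\circ,W\psi^\circ\ra.
\]
Let $\mathcal W$ be the affine space of those $W$ for which $\nu_W$ is supported on $R$. By Lemma~\ref{lem:gap}, $\nu=\nu_{W_0}$ for some $W_0\in\mathcal W$ of norm less than one. Let $W\in\mathcal W$ have minimal norm $\rho<1$. If $\rho=0$ we are done. We assume $\rho>0$ and construct a rank decoder.

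\smallskip\noindent{\em A dual certificate.}
Separate $\mathcal W$ from the open ball of radius $\rho$, and take the singular value decomposition of the separating functional. This gives $\phi_1,\dots,\phi_d$ and $\psi_1,\dots,\psi_d$ with $\sum_k\|\phi_k^\circ\|^2=\sum_k\|\psi_k^\circ\|^2=1$ and
\begin{equation}\label{eq:dual}
\sum_k\la\phi_k^\circ,W'\psi_k^\circ\ra=\rho\qquad\text{for all }W'\in\mathcal W.
\end{equation}
Expanding the tensor power of $\nu_W$ gives
\[
F(\nu_W)(\phi\otimes\psi)=\kappa(\phi\otimes\psi)+\sum_{S\ne\emptyset}\la\phi_S,W_S\psi_S\ra.
\]
The last sum depends only on $\phi^\circ$ and $\psi^\circ$. Since $\nu$ is stationary and nonnegative, the projections of $F$ satisfy $P_{x,a}P_{y,b}=0$ for $(x,y)\in R^n$ and $(a,b)\notin R$. So $F(\nu_W)=\nu_{W'}$ for some $W'\in\mathcal W$, and by \eqref{eq:dual} Lemma~\ref{lem:equality} applies.

Let $\mathcal E$ be the span of the functions $\phi\otimes\psi$ on $D\times D'$ with $\phi\in N_0$ or $\psi\in N_0$. By \eqref{eq:dual}, every signed measure on $R$ that annihilates $\mathcal E$ also annihilates $\sum_k\phi_k\otimes\psi_k$. So this function agrees on $R$ with some $\zeta\in\mathcal E$, and
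\begin{equation}\label{eq:tight}
\sum_k(\phi_k)_F(x)\,(\psi_k)_F(y)=\sum_{a,b}\zeta(a,b)\,P_{x,a}P_{y,b}\qquad\text{for }(x,y)\in R^n.
\end{equation}

Let $X$ and $Y$ be atoms of the invariant algebras $C(D)\cap N_0$ and $C(D')\cap N_0$. On $X^n\times Y^n$, the right side of \eqref{eq:tight} is a function of $x$ plus a function of $y$. Call $X_0\times Y_0$ a {\em cell} if, for some such $X,Y$, the sets $X_0,Y_0$ are the parts of a connected component of $R\cap(X\times Y)$ with at least one edge. By Lemma~\ref{lem:path} and (G1), every normalized $f$ satisfies
\begin{equation}\label{eq:biorth}
\sum_k\big(\Delta_i^{a,a'}(\phi_k)_f\big)\big(\Delta_j^{b,b'}(\psi_k)_f\big)=0\qquad(i\ne j)
\end{equation}
whenever the rectangle $\{a,a'\}\times\{b,b'\}$ lies in a cell.

\smallskip\noindent{\em The measure $\kappa$ lives on the cells.}
Since $\nu-\kappa$ annihilates $\mathcal E$, the restrictions of $\nu$ and $\kappa$ to $X\times Y$ have the same marginals. Let $X_0\times Y_0\subseteq X\times Y$ be a cell, and let $r=\nu(X_0\times Y_0)$. As $1_X,1_Y\in N_0$, we may form $\xi=1_{X_0}1_Y\in N(L)$ and $\eta=1_X1_{Y_0}\in N(L')$. Then
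\[
\|\xi\|^2=\kappa(X_0\times Y)=\nu(X_0\times Y)=r,
\]
and likewise $\|\eta\|^2=r$. Bimodularity gives $\la\xi,T\eta\ra=\la1_{X_0},T1_{Y_0}\ra=r$. By Lemma~\ref{lem:gap} this forces $\xi=\eta\in N_0$. Using bimodularity again, we get $\kappa(X_0\times Y_0)=\la E_0\xi,E_0\eta\ra=r$.

The cells are disjoint and cover $R$. So $\kappa$ is supported on their union, and $\nu-\kappa$ has zero marginals on each cell. Consequently $\nu-\kappa$ is a linear combination of measures $(\delta_{a'}-\delta_a)\otimes(\delta_{b'}-\delta_b)$ whose rectangles lie in cells. Fix such a combination, and let $K$ be the sum of the absolute values of its coefficients.

\smallskip\noindent{\em The decoder.}
Let $g$ be the unary minor of a normalized $f$. By (G2), $g$ fixes $\nu-\kappa$. So \eqref{eq:dual} gives
\[
\sum_{a,b}(\nu-\kappa)(a,b)\sum_k\tau\big((\phi_k)_g(a)\,(\psi_k)_g(b)\big)=\rho.
\]
For a rectangle in our combination, define
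\[
\Xi_{f,i}=\sum_k\big(\Delta_i^{a,a'}(\phi_k)_f\big)\big(\Delta_i^{b,b'}(\psi_k)_f\big).
\]
Use the first rectangle, in a fixed order, for which the single operator $\Xi_g$ has $|\tau(\Xi_g)|\ge\rho/K$. This choice is the same for all minors of $f$.

The operators $\Xi_{f,i}$ are uniformly bounded. By \eqref{eq:biorth} they add up correctly under minors, and in particular $\sum_i\Xi_{f,i}=\Xi_g$. Again by \eqref{eq:biorth}, the diagonal matrix with entries $\Xi_{f,i}$ is the product of an $|I|\times d$ matrix and a $d\times|I|$ matrix. Hence $\sum_i\rk(\Xi_{f,i})\le d$. This is a rank decoder, which contradicts Proposition~\ref{prop:rank}.
\end{proof}

\section{The dichotomy and its consequences}\label{sec:dich}

\paragraph{{\bf From flat solutions to quantum strategies.}}
We now combine the three properties of Section~\ref{sec:tree}.

\begin{theorem}\label{thm:main}
If $\Gamma$ is not hard, then every instance with a flat solution has quantum value one.
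\end{theorem}

\begin{proof}
By Proposition~\ref{prop:stat} there is a stationary flat solution. Let $D_v$ be the support of $\mu_v$. For a constraint $c=(u,v,R)$, let $L_c$ be the intersection of $C(D_u)$ and $C(D_v)$ inside $L^\infty(\nu_c)$. It is invariant by Lemma~\ref{lem:gap}.

Form a graph on the pairs $(v,L)$, where $L\subseteq C(D_v)$ is invariant. For each $c=(u,v,R)$ and each invariant $L\subseteq L_c$, join the copies of $L$ at $u$ and at $v$. We call the components of this graph {\em classes}. Each edge carries an isomorphism that respects the trace and $\theta$. By flatness, the composite isomorphism along a path from $(v,L)$ to $(v,L')$ fixes every projection. So a class contains at most one algebra at each variable, and all its algebras are canonically identified.

We process the classes in order of increasing dimension. Let $J_v$ be generated by the algebras at $v$ that have been processed. We maintain an embeddable algebra $\mathcal P$ and embeddings $\sigma_v:J_v\to\mathcal P$ that agree on every processed class. After the one-dimensional classes we may take $J_v=\mathcal P=\C$.

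At any stage, such embeddings give embeddings of the tree algebras. Indeed, the maps $\id\otimes\sigma_v^{\otimes n^k}$ embed $N^{(k)}(J_v)$ in $M_k\otimes\mathcal P^{\otimes n^k}$. Passing to an ultraproduct over $k$, we obtain embeddings
\[
\hat\sigma_v:N(J_v)\to\hat{\mathcal P}
\]
into one embeddable algebra. If $\sigma_u$ and $\sigma_v$ agree on identified copies of an invariant algebra, then $\hat\sigma_u$ and $\hat\sigma_v$ agree on its tree algebra.

\smallskip\noindent{\em Adding a class.}
Let $L$ be the algebra of the next class, and let $U$ be the set of variables at which it occurs. Let $L_*$ be generated by the proper invariant subalgebras of $L$. These have all been processed. So $L_*\subseteq J_v$ for every $v\in U$, and these $\sigma_v$ agree on $L_*$.

If $L'$ is a processed algebra at $v\in U$, then $L'\ne L$ and $\dim L'\le\dim L$. Hence $L\cap L'\subseteq L_*$. Proposition~\ref{prop:distr} and Lemma~\ref{lem:lattice} give
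\[
N(L)\cap N(J_v)=\bigvee_{L'}N(L\cap L')=N(L_*).
\]
For an atom $t$ of $L$ put $m_t=E_{N(L_*)}(1_t)$. By Proposition~\ref{prop:square}, $m_t=E_{N(J_v)}(1_t)$ for every $v\in U$. Therefore $m_t$ commutes with $J_v$, and $\tau(rm_t)=\tau(r1_t)$ for $r\in J_v$.

The $m_t$ need not commute with each other. Let $\mathcal A$ be the von Neumann algebra that they generate, let $Z$ be its centre, and put $z_t=E_Z(m_t)$. Each $r\in J_v$ commutes with $\mathcal A$, so $E_{\mathcal A}(r)\in Z$. It follows that
\begin{equation}\label{eq:law}
\tau(rz_t)=\tau(E_{\mathcal A}(r)z_t)=\tau(E_{\mathcal A}(r)m_t)=\tau(r1_t).
\end{equation}

The operators $\hat\sigma_v(z_t)$ do not depend on $v\in U$. They commute, are positive, and sum to $1$. Cutting $[0,1]$ into consecutive intervals of these lengths gives a PVM $(q_t)$ in $\hat\sigma_v(Z)\otimes L^\infty[0,1]$, and integrating $q_t$ over $[0,1]$ returns $\hat\sigma_v(z_t)$. For $v\in U$ this PVM commutes with $\hat\sigma_v(J_v)\otimes1$. By \eqref{eq:law} its joint distribution with that algebra is the correct one. Hence
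\[
r1_t\longmapsto(\hat\sigma_v(r)\otimes1)\,q_t
\]
defines an embedding of $J_v\vee L$ in $\hat{\mathcal P}\otimes L^\infty[0,1]$. For $v\notin U$ we use $r\mapsto\hat\sigma_v(r)\otimes1$. The new embeddings agree on the old classes and on the new one.

\smallskip\noindent{\em Checking the constraints.}
At the end $J_v=C(D_v)$ for all $v$. Put $P_{v,a}=\hat\sigma_v(1_a)$ for $a\in D_v$, and $P_{v,a}=0$ otherwise. Let $c=(u,v,R)$, let $(a,b)\in(D_u\times D_v)\setminus R$, and let $E_0$ be the expectation onto $N(L_c)$. By Proposition~\ref{prop:support}, the support projections $s_a,s_b\in N(L_c)$ of $E_0(1_a)$ and $E_0(1_b)$ are orthogonal. We have $\tau((1-s_a)1_a)=\tau((1-s_a)E_0(1_a))=0$, so $1_a\le s_a$. Likewise $1_b\le s_b$. Since $\hat\sigma_u$ and $\hat\sigma_v$ agree on $N(L_c)$, we get $P_{u,a}P_{v,b}=0$. Thus $P$ is an operator solution in an embeddable algebra.
\end{proof}

\begin{proof}[Proof of Result~\ref{res:main}]
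Quantum value one implies $\omega(\DNN,\calG(\calI))=1$, which implies that $\calI$ has a flat solution. If $\Gamma$ is not hard, Theorem~\ref{thm:main} makes the three conditions equivalent, and Proposition~\ref{prop:flat} tests them in polynomial time. Conversely, (i) provides a separating algorithm, so it excludes (ii).
\end{proof}

\begin{remark}
Suppose that every relation of $\Gamma$ is the graph of a partial function, as in the oracular model. Then $L_c=C(D_v)$ for each $c=(u,v,R)$, so Proposition~\ref{prop:support} and Theorem~\ref{thm:mip} are not needed. The rest of the proof uses only the closure properties of embeddable algebras, which also hold for the class of all tracial algebras. By \cite{PSSTW}, Result~\ref{res:main} therefore holds for these templates with the commuting operator value in place of $\qv$.
\end{remark}

\paragraph{{\bf The dividing line is not computable.}}
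Let $\calI$ be an instance of any template. Define a template $\Gamma_\calI$ on $V\times A$ that has the relation $\{((u,a),(v,b)):(a,b)\in R\}$ for each constraint $(u,v,R)$ of $\calI$. Then $\calI$ is naturally an instance of $\Gamma_\calI$. This does not affect whether it has a classical, operator or flat solution.

\begin{proposition}\label{prop:meta}
We have $\qv(\calG(\calI))=1$ if and only if $\Gamma_\calI$ is not hard and $\calI$ has a flat solution.
\end{proposition}

\begin{proof}
One direction is Theorem~\ref{thm:main}. For the other, let $\calI$ have an embeddable operator solution, and hence a flat one. Consider any instance of $\Gamma_\calI$ with a fractional solution. All the constraints on one of its variables confine that variable to the same set $\{v\}\times A$. Giving it the PVM of $v$ yields an operator solution. So linear programming recognizes the instances of $\Gamma_\calI$ with quantum value one, and $\Gamma_\calI$ is not hard.
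\end{proof}

\begin{proof}[Proof of Result~\ref{res:meta}]
By Propositions~\ref{prop:flat} and~\ref{prop:meta}, an algorithm that recognizes hard templates would decide whether an arbitrary instance has quantum value one. This contradicts Theorem~\ref{thm:lin}.

Now let $\calI$ be the Mermin--Peres magic square, written as a projection system. It has a finite-dimensional operator solution and no classical one. So $\Gamma_\calI$ satisfies (i). It does not have bounded width, since for such templates the semidefinite relaxation decides classical satisfiability \cite{BK16}.
\end{proof}

\paragraph{{\bf Graph homomorphisms.}}
By Theorem~\ref{thm:main}, a single instance with a flat solution and quantum value less than one proves that a template is hard. As an illustration we derive the quantum analogue of the Hell--Ne\v{s}et\v{r}il theorem, stated as Conjecture~4.1 in \cite{KN}.

\begin{corollary}
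For every loopless non-bipartite graph $H$, it is undecidable whether a given graph has a quantum homomorphism to $H$.
\end{corollary}

\begin{proof}
Choose an odd cycle in $H$, and let every $\nu_c$ be uniform on its edges, taken in both directions. The support is connected as a bipartite graph. So only sets of measure zero or one are joined, and this is a flat solution of every instance. In an operator solution for the clique $K_m$, the projections $P_{v,a}$ with a fixed $a$ are orthogonal. Summing their traces gives $m\le|V(H)|$. So large cliques have quantum value less than one, and the template is hard. Instances with a loop have no operator solution, so we may restrict the inputs to graphs.
\end{proof}

\appendix

\section{Linear systems modulo a prime}\label{app}

In this appendix we prove Theorem~\ref{thm:lin}. Fix a prime $p$ and write $[x,y]=xyx^{-1}y^{-1}$. A {\em weighted system} is a finite group presentation in which each generator has a positive integer weight $w(x)$. Its relations are $x^p=1$ for all generators, together with some relations of the following types:
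\begin{itemize}
\item[(C)] $[x,y]=1$;
\item[(L)] $xy=z$ and $[x,y]=1$, where $w(x)=w(y)=w(z)$;
\item[(H)] $[x,y]=z$ and $[x,z]=[y,z]=1$, where $w(z)=w(x)+w(y)$.
\end{itemize}
In a {\em loosely weighted} system, the conditions on the weights are required only modulo $p-1$. A weighted system with all weights equal to one is a homogeneous linear system, since (C) can be imposed by (L) with a new generator.

Fix a generator $y_*$ of weight one. A system $\Sigma'$ that also contains $y_*$ {\em simulates} $\Sigma$ if two conditions hold. First, if $y_*=1$ in $\Sigma$, then $y_*=1$ in $\Sigma'$. Second, each finite-dimensional unitary representation of $\Sigma$ gives one of $\Sigma'$ in which $y_*$ is replaced by $y_*\otimes1$.

Let $K$ be a finite group with a central element $\zeta$ of order $p$, and let $z$ be a unitary with $z^p=1$. The representation of $K$ induced from $\zeta\mapsto z$ consists of block matrices whose blocks are zero or powers of $z$. It sends $\zeta$ to $z\otimes1$, and it commutes with $x\otimes1$ whenever $x$ commutes with $z$. We call this {\em attaching $K$ along $z$}. We write $U_m$ for the group of upper unitriangular $m\times m$ matrices over $\Fp$, and $u_{ij}$ for its elementary matrices. We attach it with $\zeta=u_{1m}$.

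\begin{lemma}\label{lem:loose}
From a loosely weighted system one can compute a weighted system that simulates it.
\end{lemma}

\begin{proof}
It suffices to add, for a given generator, a copy whose weight is larger by $p-1$. Each relation can then be imposed on copies of suitable weights.

Let $B=B_0\oplus\dots\oplus B_p$ be the quotient of $\Fp[t_1,\dots,t_{2p-1}]$ by the $t_i^2$, by $\sum_it_i$, and by all terms of degree greater than $p$. The elementary symmetric polynomials satisfy $k!\,e_k=e_1^k=0$ in $B$. Hence
\begin{equation}\label{eq:carry}
\prod_i(1+t_i)=1+e_p.
\end{equation}
Moreover $e_p\ne0$. Indeed, the sum of the coefficients of the squarefree monomials of degree $p$ vanishes on multiples of $e_1$, and on $e_p$ it equals $\binom{2p-1}{p}\equiv1$.

Choose a homogeneous basis of $B$ that contains $1$ and $e_p$. Let $K$ be the group of operators $1+N$ on $B$ such that $N$ raises degrees. It is generated by elementary matrices, which we weight by the amount by which they raise the degree. The relations $x^p=1$, (C) and (H) among these present $K$, since they allow every word to be collected in a fixed order. Multiplication by $1+e_p$ is a central generator $\zeta$ of weight $p$.

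Since $t_i^2=0$, multiplication by $1+t_i$ is the product of the commuting operators $1+t_i|_{B_j}$ for $0\le j<p$. Each of these is a product of commuting generators of weight one. By (L) we may name these products, and then the partial products in \eqref{eq:carry}, as new generators of weight one. We obtain a weighted presentation of $K$ in which $\zeta$ has both a name of weight $p$ and a name of weight one.

To copy a generator $x$ of weight one, add this presentation and identify the second name with $x$. Representations extend by attaching $K$ along $x$. To copy a generator $z$ of weight $k\ge2$, add $a,b$ of weights $1,k-1$ and the relation (H) $[a,b]=z$. Representations extend by attaching $U_3$ along $z$. Then add a copy $a'$ of $a$ of weight $p$, and name $[a',b]$ by (H).
\end{proof}

\begin{lemma}\label{lem:weight}
From a weighted system one can compute a system with all weights equal to one that simulates it.
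\end{lemma}

\begin{proof}
Let $(a,b)$ and $(a',b')$ be pairs of generators with $w(a)=w(a')$ and $w(b)=w(b')$. To {\em match} them, we require $a,b$ to commute with $a',b'$, name $aa'^{-1}$ and $bb'$ by (L), and require these two to commute. This gives $[a,b][a'^{-1},b']=1$. So $[a,b]$ commutes with all four generators, equals $[a',b']$, and has order dividing $p$. Conversely, two commuting pairs with equal commutators satisfy these relations.

Let $k\ge2$ be the largest weight. We eliminate the generators of weight $k$, and the lemma then follows by induction. Replace each such $z$ by a pair $(a_z,b_z)$ of weights $1,k-1$, matched with a second new pair. The commutator $[a_z,b_z]$ stands for $z$. The relations that involve weight $k$ are replaced as follows.

For a relation (C) between distinct generators, we replace each generator of weight $k$ by the two members of its pair. For a relation (L) $z_1z_2=z_3$, we add mutually commuting pairs $(a_1,b_1)$ and $(a_2,b_2)$, matched with the pairs of $z_1$ and $z_2$. We then name $a_1a_2$ and $b_1b_2$, and match this pair with the pair of $z_3$.

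For a relation (H) $[x,y]=z$ with $w(x)=1$, we match $(x,y)$ with $(a_z,b_z)$. If $w(x)=i\ge2$, we add generators $a,b,c,r,s$ of weights $1,\ i-1,\ k-i,\ i,\ k-1$. We impose $[a,b]=r$ and $[b,c]=s$ by (H), and $[a,c]=[r,s]=1$ by (C). Then $asa^{-1}=[rb,c]=s[r,c]$, and so $[a,s]=[r,c]$. We match $(r,c)$ with $(x,y)$, and $(a,s)$ with $(a_z,b_z)$.

By construction, the elements $[a_z,b_z]$ satisfy all the old relations. Conversely, take a representation of the old system. For each new pair, attach $U_3$ along the operator $z$ that the pair stands for, and use $(u_{12},u_{23})$. For each quintuple $a,b,c,r,s$, attach $U_4$ along $z$ and use $u_{12},u_{23},u_{34},u_{13},u_{24}$. An attached group commutes with every earlier operator that commutes with its $z$. Hence all the new relations hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
By Slobodskoi's theorem \cite{Slb}, in the form given in \cite[Section~2]{BW}, there is a finitely presented group $G$ for which no algorithm separates the words that are trivial in $G$ from those that are nontrivial in some finite quotient. Let $S$ be a finite generating set that contains $1$ and is closed under inverses.

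The Steinberg group $\mathrm{St}_4(\Fp[G])$ has generators $x_{ij}(r)$, for distinct $i,j\in\{1,\dots,4\}$ and $r\in\Fp[G]$, and relations
\[
x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad[x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')\quad(i\ne k),
\]
\[
[x_{ij}(r),x_{kl}(r')]=1\quad(j\ne k,\ i\ne l).
\]
It is generated by the finite set $X$ of all $x_{ij}(s)$ with $s\in S\cup\{-1\}$. By Krsti\'c and McCool \cite{KM}, $\mathrm{St}_4$ of a finitely presented ring is finitely presented. So finitely many Steinberg generators and relations imply all relations among the elements of $X$. Give $x_{ij}(r)$ the least positive weight congruent to $j-i$ modulo $p-1$. After adding relations that hold in the Steinberg group, these generators and relations form a fixed loosely weighted system.

Given a word $g=s_1\cdots s_m$ over $S$, pad it so that $m$ is even. Put $y_0=x_{12}(1)$. By (H), add generators $y_l=[y_{l-1},x_{23}(s_l)]$ for odd $l$ and $y_l=[y_{l-1},x_{32}(s_l)]$ for even $l$. By (L), add $y_*=y_m\,x_{12}(-1)$, with weight one. This is a word in $X$ that represents $x_{12}(g-1)$.

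If $g=1$ in $G$, then $y_*=1$ in this system. If $g\ne1$ in a finite quotient $\bar G$, then $y_*$ maps to an element of order $p$ in the finite group $\mathrm{GL}_4(\Fp[\bar G])$. In the regular representation of that group, $y_*$ is unitarily equivalent to $e^{2\pi i/p}y_*$.

By Lemmas~\ref{lem:loose} and~\ref{lem:weight}, we can compute a homogeneous linear system with the same two properties. Take two disjoint copies of it, with distinguished variables $y_*$ and $y_*'$, and add the equation $y_*'=y_*+1$. Multiplicatively it reads $y_*'=e^{2\pi i/p}y_*$. If $g=1$ in $G$, the resulting system has no operator solution. If $g$ is nontrivial in a finite quotient, two conjugate representations give a finite-dimensional one.
\end{proof}

\end{document}
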